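\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{say}[thm]{}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{thm}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\lcg}{\operatorname{lcg}}
\newcommand{\diff}{\operatorname{Diff}}
\newcommand{\supp}{\operatorname{Supp}}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\proj}{\operatorname{Proj}}
\newcommand{\rdown}[1]{\lfloor{#1}\rfloor}

\begin{document}

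\title{Log canonical gaps and minimal volumes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Koll\'ar and Kov\'acs prove in \cite{KK} that a closed subset of an $n$-dimensional log canonical pair is Du~Bois once its minimal log discrepancy is below the log canonical gap $\lcg(n)$, and that no larger constant works. The gap is positive by \cite{HMX14}, but that proof gives no information on its size.

Let $c_1,c_2,\dots$ be Sylvester's sequence $2,3,7,43,\dots$ and put $u_n=c_1\cdots c_n$, so that $u_0=1$ and $c_{n+1}=u_n+1$. Two conjectures of Koll\'ar involve these numbers. The {\it gap conjecture} says that $\lcg(n)=1/u_n$; see \cite{Kol97,Kol08}. The {\it volume conjecture} says that the smallest volume $v(m)$ of an $m$-dimensional pair of general type with standard coefficients is $u_{m+2}^{-m}$; see \cite{Kol94,HMX13}.

We show that the second conjecture implies the first, with a gain of two in the dimension. It also implies the expected optimal bounds in three related problems. The invariants are defined in (\ref{gap.defn}) and (\ref{vol.defn}).

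\begin{thm}\label{sharp.thm}
Let $n\geq 3$, and assume that $v(m)=u_{m+2}^{-m}$ for $1\leq m\leq n-2$. Then the following hold.
\begin{enumerate}
\item $\lcg(n)=1/u_n$.
\item The gap $\delta(n)$ for the coefficients of $(n-1)$-dimensional log Calabi--Yau pairs equals $1/u_n$.
\item If $(S,\Delta)$ is a projective, klt pair of dimension $n-1$ with standard coefficients and $K_S+\Delta\equiv 0$, then all its log discrepancies are at least $1/u_n$.
\item If $(Y,\Delta)$ is a projective, log canonical pair of dimension $n-1$ with standard coefficients, $K_Y+\Delta$ is ample and $\rdown{\Delta}\neq 0$, then $(K_Y+\Delta)^{n-1}\geq u_n^{-(n-1)}$.
\end{enumerate}
The bounds in {\rm (3)} and {\rm (4)} are attained.
\end{thm}

With no hypothesis, the same argument bounds the gap by the square root of the minimal volume.

\begin{thm}\label{sqrt.thm}
For every $n\geq 3$,
\[
\lcg(n)\ \geq\ \delta(n)\ \geq\ \tfrac14\,(2n)^{-n/2}\min_{1\leq m\leq n-2}\sqrt{v(m)}.
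\]
\end{thm}

We do not prove the volume conjecture, so for $n\geq 4$ Theorem~\ref{sharp.thm} is a reduction of the gap conjecture, not a proof of it. For $n=3$ the hypothesis is Hurwitz's bound $v(1)=\frac1{42}$. In that case we recover, without any classification, the value $\lcg(3)=\frac1{42}$ and the volume bound $\frac1{1764}$ of \cite{Kol94}. For $n=4$, Theorem~\ref{sqrt.thm} and the effective bound for $v(2)$ in \cite{AM} give a computable constant in the Du~Bois theorem of \cite{KK}.

Gaps on surfaces for other coefficient sets are computed in \cite{LS,HS}. In higher dimensions, volumes and thresholds are linked by the induction of \cite{HMX14}, which passes through birational boundedness and does not keep track of constants. We use its standard reductions, but replace boundedness with one inequality, Theorem~\ref{main.ineq}. This inequality is an equality for Sylvester's example.

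\medskip

We work over $\C$, all boundaries have rational coefficients, and the terminology is that of \cite{KM,Kol13}. We abbreviate log canonical to lc.

\begin{defn}[Gaps]\label{gap.defn}
As in \cite{KK}, $\lcg(n)$ is the largest $\epsilon$ such that, whenever $X$ is $\Q$-factorial of dimension $n$, $D$ is an effective $\Z$-divisor and $(X,dD)$ is lc for some $d>1-\epsilon$, the pair $(X,D)$ is lc too.

The {\it standard} coefficients are $1$ and the numbers $1-\frac1m$ for integers $m\geq 1$. Let $0<\epsilon\leq\frac12$. A boundary is {\it $\epsilon$-standard} if each of its coefficients is standard or lies in $(1-\epsilon,1)$. For $n\geq 1$, let $\delta(n)$ be the supremum of those $\epsilon\in(0,\frac12]$ for which the following holds.
\begin{enumerate}
\item[($*$)] If $(S,B)$ is a projective, lc pair of dimension $\leq n-1$, $B$ is $\epsilon$-standard and $K_S+B\equiv 0$, then no coefficient of $B$ lies in $(1-\epsilon,1)$.
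\end{enumerate}
The supremum of the empty set is taken to be 0. Since the intervals are open, ($*$) holds exactly when $\epsilon\leq\delta(n)$. We set $\delta(0)=1$. The sequence $\delta(n)$ is nonincreasing, and $\delta(1)=\frac12$. For $S=\PP^1$ the condition is that the coefficients add up to 2, and this gives $\delta(2)=\frac16$.
\end{defn}

\begin{defn}[Minimal volume]\label{vol.defn}
Let $v(m)$ be the infimum of $(K_Y+\Delta)^m$ over all projective, lc pairs $(Y,\Delta)$ of dimension $m$ such that $\Delta$ has standard coefficients and $K_Y+\Delta$ is ample. It is positive by \cite{HMX13,HMX14}.
\end{defn}

\begin{exmp}\label{sylv.exmp}
We have $\sum_{i\leq n}1/c_i=1-1/u_n$. This is the log canonical threshold of $z_1^{c_1}+\cdots+z_n^{c_n}$, so $\lcg(n)\leq 1/u_n$.

Let $H_0,\dots,H_n$ be general hyperplanes in $\PP^{n-1}$ and set $\Delta=\sum_{i=1}^n(1-\frac1{c_i})H_i$. Then $\bigl(\PP^{n-1},\Delta+(1-\frac1{u_n})H_0\bigr)$ attains the bound in (\ref{sharp.thm}.3), and $(\PP^{n-1},\Delta+H_0)$ attains the bound in (\ref{sharp.thm}.4). The pair $(H_0,\Delta|_{H_0})$ has volume $u_n^{-(n-2)}$; it is the conjectural minimizer for $v(n-2)$.
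\end{exmp}

\subsection*{The product inequality}{\ }

\noindent
If $w_i=1/a_i$ are unit fractions and $\sum w_i=1-\epsilon<1$, then clearing denominators gives $\prod w_i\leq\epsilon$. Soundararajan \cite{Sou} deduces $\epsilon\geq 1/u_n$ from this and from inductive bounds on the partial sums. Similar inequalities solve the corresponding problem for lattice simplices \cite{AKN}. The next theorem supplies such numbers $w_i$ when there are no coordinates and no torus of large rank.

\begin{thm}\label{main.ineq}
Let $S$ be a $\Q$-factorial, klt, Fano variety of dimension $n-1\geq 2$ and Picard number $1$. Let $\Delta$ be a boundary with standard coefficients and $\rdown{\Delta}=0$, and let $D\not\subset\supp\Delta$ be a prime divisor. Assume that, for some $0<\epsilon<\delta(n-1)$, the pair $\bigl(S,\Delta+(1-\epsilon)D\bigr)$ is lc and $K_S+\Delta+(1-\epsilon)D\equiv 0$.

Then there are numbers $w_1\geq\cdots\geq w_n>0$ such that
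\begin{enumerate}
\item $w_1+\cdots+w_n=1-\epsilon$,
\item $w_1+\cdots+w_k\leq 1-\delta(k)$ whenever $k<n$ and $w_k>w_{k+1}$, and
\item $(D^{n-1})\cdot w_1\cdots w_n\leq\epsilon$.
\end{enumerate}
\end{thm}

The $w_i$ are the Harder--Narasimhan slopes of the log tangent sheaf of a cyclic cover of the cone over $S$. In Example~\ref{sylv.exmp} the cover of the affine cone is $\C^n$, and $w_i=1/c_i$. Minimal volumes enter only through the factor $(D^{n-1})$, which we bound by adjunction to $D$.

\begin{say}[Results that we use]\label{props.say}{\ }

\medskip\noindent{\it Property \thethm.1.} Every lc pair has a $\Q$-factorial, crepant, dlt modification whose exceptional divisors have coefficient 1 \cite[Sec.1.4]{Kol13}. If $(Y,B)$ is projective, $\Q$-factorial and dlt, and $K_Y+B$ is not pseudo-effective, then some $(K_Y+B)$-MMP ends with a Mori fiber space. A divisor with log discrepancy $\leq 1$ over a klt pair can be extracted without extracting any other divisor. For the last two statements see \cite{BCHM}.

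\medskip\noindent{\it Property \thethm.2.} \cite[3.6.2]{BCHM} Let $g$ be a projective, birational morphism of normal varieties and $\Gamma\neq 0$ an effective, $\Q$-Cartier, $g$-exceptional divisor. Then some component of $\Gamma$ is covered by $g$-contracted curves $C$ with $\Gamma\cdot C<0$.

\medskip\noindent{\it Property \thethm.3.} \cite[Secs.3.3 and 4.1]{Kol13} Let $(Y,E+\sum b_iB_i)$ be lc, with $E$ and the $B_i$ prime divisors and $b_i>0$. The normalization $E^\nu$, together with the different, is an lc pair. Let $P\subset E^\nu$ be a prime divisor. Either its coefficient in the different is 1 and its image lies on none of the $B_i$, or its coefficient is
\[
\tfrac1m\bigl(m-1+\textstyle\sum k_ib_i\bigr)\leq 1 .
\]
Here $m$ and the $k_i$ are positive integers, and the sum runs over those $B_i$ that contain the image of $P$.

\medskip\noindent{\it Property \thethm.4.} The Harder--Narasimhan filtration of a torsion free sheaf on a normal, polarized variety restricts to the Harder--Narasimhan filtration on a general complete intersection curve of large degree \cite{MR,Fle}. On a smooth, projective curve, tensor products and symmetric and exterior powers of semistable bundles are semistable.

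\medskip\noindent{\it Property \thethm.5.} \cite{BM,KST} Let $\cF\subset T_V$ be a foliation on a normal, projective variety. If its restriction to a general complete intersection curve is ample, then its general leaf is algebraic. See also \cite[1.1]{CP19}.

\medskip\noindent{\it Property \thethm.6.} \cite[2.11]{CP15}, see also \cite[Sec.3]{CP19}. Let $p:Y\to Z$ be a surjective morphism with connected fibers between smooth, projective varieties, smooth outside an snc divisor of $Z$ whose preimage has snc support. Let $B$ be an snc boundary such that $K_Y+B$ is pseudo-effective on the very general fiber. Then $K_{Y/Z}+B^{\rm hor}-R(p)$ is pseudo-effective. Here $B^{\rm hor}$ is the part of $B$ that dominates $Z$, and $R(p)=\sum(m_F-1)F$, where $F$ runs over the prime divisors that map onto a divisor and $m_F$ is the multiplicity of $F$ in $p^*p(F)$.
\end{say}

\subsection*{Rounding up coefficients}{\ }

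\noindent
The arguments of this part are the usual ones, as in \cite{HMX14}. We give them because the exact constants and dimensions matter.

\begin{lem}\label{diff.lem}
Let $(Y,B)$ be lc, with $B$ $\epsilon$-standard, and let $E$ be a component of $\rdown{B}$. Then the different on $E^\nu$ is $\epsilon$-standard, and it is standard if $B$ is. If a prime divisor $P\subset E^\nu$ maps into a component of $B$ with coefficient in $(1-\epsilon,1)$, then the coefficient of $P$ also lies in $(1-\epsilon,1)$.
\end{lem}

\begin{proof}
All nonzero coefficients of $B$ are at least $\frac12$. So the sum $\sum k_ib_i$ in (\ref{props.say}.3) is $0$, or $\frac12+\frac12$, or a single coefficient $b$. Only the last case can occur if one of the $b_i$ exceeds $\frac12$. The coefficient of $P$ is, respectively, $1-\frac1m$, $1$ or $1-\frac{1-b}m$.
\end{proof}

\begin{lem}\label{local.lem}
Let $(X,B)$ be a $\Q$-factorial, lc pair of dimension $\leq n$, with $B$ $\epsilon$-standard and $\epsilon\leq\delta(n)$. Let $B^+$ be obtained by raising all coefficients in $(1-\epsilon,1)$ to $1$. Then $(X,B^+)$ is lc. In particular, $\lcg(n)\geq\delta(n)$.
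\end{lem}

\begin{proof}
Suppose not, and set $T=B^+-B$. After replacing $B$ with the last lc boundary on the segment from $B$ to $B^+$, we may assume that $(X,B+sT)$ is not lc for any $s>0$. The components of $T$ still have coefficients in $(1-\epsilon,1)$ in $B$.

Let $g:(Y,B_Y)\to(X,B)$ be a dlt modification, and write $g^*T=T_Y+\Gamma$, where $T_Y$ is the birational transform. Since $T_Y$ contains no lc center of $(Y,B_Y)$, we have $\Gamma\neq 0$. By (\ref{props.say}.2), some exceptional divisor $E$ is covered by contracted curves $C$ with $T_Y\cdot C=-\Gamma\cdot C>0$. Thus the divisor $T_Y|_E$ dominates $g(E)$.

Restrict the different on $E$ to a component of a general fiber of $E\to g(E)$ that meets $T_Y$. We get a projective, lc pair of dimension $\leq n-1$ with numerically trivial log canonical class. By Lemma~\ref{diff.lem} it violates ($*$).
\end{proof}

A reduced boundary component improves ($*$) by one dimension.

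\begin{lem}\label{reduced.lem}
Let $(S,B)$ be a projective, $\Q$-factorial, lc pair of dimension $\leq n$ and Picard number $1$, with $K_S+B\equiv 0$ and $\rdown{B}\neq 0$. If $B$ is $\epsilon$-standard and $\epsilon\leq\delta(n)$, then no coefficient of $B$ lies in $(1-\epsilon,1)$.
\end{lem}

\begin{proof}
Suppose that $D$ has coefficient $b\in(1-\epsilon,1)$, and let $E$ be a component of $\rdown{B}$. If $\dim S=1$, the remaining coefficients add up to $1-b\in(0,\frac12)$, which is impossible. Otherwise the ample divisor $D$ meets $E$ in a divisor. By Lemma~\ref{diff.lem}, the different on $E^\nu$ violates ($*$).
\end{proof}

\begin{lem}\label{psef.lem}
Let $G$ be a smooth, projective variety of dimension $k\geq1$ and $\Theta+D$ an snc boundary, where $\Theta$ has standard coefficients and $D$ is reduced. Assume that $K_G+\Theta+\tau D$ is pseudo-effective for some $\tau<1$.
\begin{enumerate}
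\item Then $K_G+\Theta+\bigl(1-\delta(k+1)\bigr)D$ is pseudo-effective.
\item If there is a nonconstant regular function on $G\setminus\rdown{\Theta}$, then $K_G+\Theta+\bigl(1-\delta(k)\bigr)D$ is pseudo-effective.
\end{enumerate}
\end{lem}

\begin{proof}
Set $\epsilon=\delta(k+1)$ in case (1) and $\epsilon=\delta(k)$ in case (2). If the claim fails, there is a rational $t\in(1-\epsilon,\tau)$ such that $K_G+\Theta+tD$ is not pseudo-effective. Its MMP gives a birational contraction $G\dashrightarrow G'$ and a Mori fiber space $G'\to Z$. We mark birational transforms with a prime.

The divisor $K_{G'}+\Theta'+sD'$ is negative over $Z$ for $s=t$ and nonnegative for $s=\tau$. So $D'$ is ample over $Z$, and $K_{G'}+\Theta'+t'D'\equiv_Z0$ for some rational $t'\in(t,\tau]$. Since $\epsilon\leq\delta(k)$, Lemma~\ref{local.lem} shows that $(G',\Theta'+t'D')$ is lc. A general fiber then violates ($*$), unless we are in case (2) and $Z$ is a point.

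In that case the given function has a pole along some prime divisor of $G'$. This divisor also appears on $G$, so it is a component of $\rdown{\Theta'}$. This contradicts Lemma~\ref{reduced.lem}.
\end{proof}

\begin{lem}\label{reduction.lem}
Let $n\geq 3$ and $\delta(n)<\eta\leq\frac12\delta(n-1)$. Then there are $S,\Delta,D,\epsilon$ as in Theorem~\ref{main.ineq} such that $\epsilon<\eta$ and $(S,\Delta+D)$ is lc.
\end{lem}

\begin{proof}
Let $(S,B)$ violate ($*$) for $\eta$, and let $D$ be a component of $B$ with coefficient in $(1-\eta,1)$. We may assume that $(S,B)$ is $\Q$-factorial and dlt. For small $s>0$, run an MMP for $K_S+B-sD\equiv-sD$. It is crepant for $K_S+B$, and it ends with a Mori fiber space on which $D$ is relatively ample. Its general fiber violates ($*$), so it has dimension $n-1$, because $\eta\leq\delta(n-1)$. Thus we may assume that $S$ is a $\Q$-factorial, klt, Fano variety of dimension $n-1$ and Picard number 1.

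Now $\rdown{B}=0$ by Lemma~\ref{reduced.lem}. By Lemma~\ref{local.lem}, raising all coefficients in $(1-\eta,1)$ to 1 gives an lc pair $(S,B^+)$.

Suppose that two components $D_1,D_2$ have coefficients $b_1,b_2\in(1-\eta,1)$. We may assume that $D_2\equiv rD_1$ with $0<r\leq 1$. Set
\[
B'=B+(1-b_2)(D_2-rD_1).
\]
Then $K_S+B'\equiv 0$, and $(S,B')$ is lc since $B'\leq B^+$. In $B'$ the coefficient of $D_2$ is 1, and that of $D_1$ lies in $(1-2\eta,1)$. As $2\eta\leq\delta(n-1)$, this contradicts Lemma~\ref{reduced.lem}. Hence $B=\Delta+(1-\epsilon)D$ with $\Delta$ standard, and $B^+=\Delta+D$.
\end{proof}

\subsection*{Slopes on cones}{\ }

\begin{defn}\label{cone.defn}
Let $R=\bigoplus_{j\geq 0}R_j$ be a normal, finitely generated, graded domain of dimension $n\geq 2$. Assume that $R_0=\C$ and that the degrees occurring in $R$ have greatest common divisor 1. Set $V=\proj R[t]$, where $\deg t=1$, and $H=(t=0)$. Then $H$ is an ample, $\Q$-Cartier, prime divisor and $V\setminus H=\spec R$. A nonzero element of $R_j$ is a rational function on $V$ with a pole of order $j$ along $H$.

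Fix an integer $e>0$ and a divisor $L\sim eH$. For a torsion free sheaf $\cF\neq0$ on $V$ put
\[
\mu(\cF)=\frac{c_1(\cF)\cdot L^{n-1}}{\operatorname{rank}\cF\cdot (L^n)} .
\]
Let $\cT=T_V(-\log H)$ be the reflexive sheaf of vector fields tangent to $H$. The {\it slopes} $w_1\geq\cdots\geq w_n$ of $(V,H,L)$ are the values of $\mu$ on the graded pieces of the Harder--Narasimhan filtration of $\cT$, each repeated according to the rank.
\end{defn}

For a polynomial ring with weights $a_i$, the slopes are the $a_i/e$ and $(L^n)=\prod w_i^{-1}$. In general this becomes an inequality. When all slopes are equal, it has the same form as the Bishop bound for Ricci-flat K\"ahler cones; see \cite{GMSY}.

\begin{prop}\label{volume.prop}
If $w_n>0$, then $(L^n)\cdot w_1\cdots w_n\leq 1$.
\end{prop}

\begin{proof}
Let $V^\circ\subset V$ be the open set where both $V$ and $H$ are smooth; its complement has codimension $\geq2$. Let $C\subset V^\circ$ be a general complete intersection of large multiples of $L$, as in (\ref{props.say}.4).

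On $V^\circ$ consider the differential operators of order $\leq q$ generated by $\cO_V$ and $\cT$. They form a locally free left $\cO_V$-module. Its dual $\cP^q$ has a filtration with graded pieces $\operatorname{Sym}^i\cT^*$ for $0\leq i\leq q$. These operators preserve $\cO_V(jH)$, so applying them to $g\in R_j$ defines a map $\cO_V(-jH)\to\cP^q$. For an integer $m>0$ we get
\[
\cE_m:=\bigoplus_{j\leq me}R_j\otimes\cO_V(-jH)|_C\longrightarrow\cP^q|_C .
\]
At a point of $C\setminus H$ this sends a function to its Taylor polynomial of order $q$. Hence it is injective for $q\gg m$.

By (\ref{props.say}.4), $\cP^q|_C$ has a filtration with semistable graded pieces. Their slopes, repeated according to the rank, are the numbers
\[
-\langle w,\alpha\rangle\,(L\cdot C)\quad\mbox{for}\quad\alpha\in\Z_{\geq 0}^n,\ |\alpha|\leq q,
\]
where $\langle w,\alpha\rangle=\sum w_i\alpha_i$. Intersecting with this filtration shows that the degree of a subsheaf of rank $r$ is at most the sum of the $r$ largest of these slopes. Let $\sigma(r)$ be the sum of the $r$ smallest terms of the family $\bigl(\langle w,\alpha\rangle\bigr)_{\alpha\in\Z_{\geq 0}^n}$, and let $r_m$ be the rank of $\cE_m$. Since $L\cdot C=e\,(H\cdot C)$, we obtain
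\begin{equation}\label{jets.eq}
\sigma(r_m)\ \leq\ \sum_{j\leq me}\tfrac je\dim R_j .
\end{equation}

Now let $m\to\infty$. We have $r_m=h^0(V,mL)\sim(L^n)m^n/n!$. By partial summation, the right side of (\ref{jets.eq}) is asymptotic to $\frac n{n+1}\,m\,r_m$. The number of $\alpha$ with $\langle w,\alpha\rangle\leq s$ is asymptotic to $s^n/(n!\prod w_i)$. Hence the left side is asymptotic to $\frac n{n+1}\,s_m\,r_m$, where $s_m^n=m^n(L^n)\prod w_i$. Therefore $(L^n)\prod w_i\leq 1$.
\end{proof}

The partial sums of the slopes are controlled by the leaves of the destabilizing foliations. Such foliations are used to bound slopes in \cite{CP15,CP19}. The additional point here is that the leaves carry nonconstant functions. This is why we get $\delta(k)$ rather than $\delta(k+1)$.

\begin{prop}\label{partial.prop}
In the notation of Definition~\ref{cone.defn}, assume that $L$ is effective, reduced and does not contain $H$. Assume also that, for some $0<\tau<1$, the pair $(V,H+\tau L)$ is lc and $K_V+H+\tau L\sim_\Q0$. If $k<n$, $w_k>w_{k+1}$ and $w_k>0$, then
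\[
w_1+\cdots+w_k\leq 1-\delta(k).
\]
\end{prop}

\begin{proof}
Let $\cF\subset\cT$ be the term of rank $k$ in the Harder--Narasimhan filtration, and let $C$ be as in the previous proof. The Lie bracket induces an $\cO_V$-linear map $\wedge^2\cF\to\cT/\cF$. It vanishes on $C$ since $2w_k>w_{k+1}$. As $C$ is general, it is zero. So the saturation $\cF'$ of $\cF$ in $T_V$ is a foliation. The bundle $\cF'|_C$ is ample, because it contains the ample bundle $\cF|_C$ of the same rank. By (\ref{props.say}.5), $\cF'$ is the relative tangent sheaf of a rational fibration.

Flatten this fibration and resolve. We get a log resolution $\pi:Y\to V$ of $(V,H+L)$ and a morphism $p:Y\to Z$ as in (\ref{props.say}.6), whose general fibers are the closures of the leaves. Moreover, every prime divisor whose $p$-image has codimension $\geq 2$ is $\pi$-exceptional. Therefore
\begin{equation}\label{KF.eq}
\pi_*\bigl(K_{Y/Z}-R(p)\bigr)=-c_1(\cF').
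\end{equation}

Let $H_Y$ and $L_Y$ be the birational transforms, and let $\Theta$ be the sum of $H_Y$ and all $\pi$-exceptional prime divisors. By assumption, $K_Y+\Theta+\tau L_Y$ is $\Q$-linearly equivalent to an effective divisor. The same holds for its restriction to a general fiber $G$ of $p$. The variety $G\setminus\Theta$ maps birationally onto a $k$-dimensional subset of $\spec R$, so it has a nonconstant regular function.

Fix a rational $t$ with $1-\delta(k)\leq t\leq 1$. By (\ref{psef.lem}.2), $K_Y+\Theta+tL_Y$ is pseudo-effective on $G$. Apply (\ref{props.say}.6), push forward to $V$ and use (\ref{KF.eq}). It follows that
\[
-c_1(\cF')+hH+tL
\]
has nonnegative intersection with $L^{n-1}$, where $h=1$ if $H_Y$ dominates $Z$, and $h=0$ otherwise.

If $h=0$, then $\cF'$ is tangent to $H$ and $\cF=\cF'$. If $h=1$, then $\cF'$ is generically transverse to $H$, so $\cF=\cF'\cap\cT$ has colength 1 in $\cF'$ at the generic point of $H$. In both cases $c_1(\cF)=c_1(\cF')-hH$. Thus $c_1(\cF)\cdot L^{n-1}\leq t\,(L^n)$, that is, $w_1+\cdots+w_k\leq t$. Let $t$ tend to $1-\delta(k)$.
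\end{proof}

\begin{proof}[Proof of Theorem~\ref{main.ineq}]
Set $B=\Delta+(1-\epsilon)D$. Since $S$ is a klt Fano variety, $K_S+B\sim_\Q0$.

\medskip\noindent{\it The cone.} Put $A=\bigoplus_{m\geq 0}H^0\bigl(S,\cO_S(mD)\bigr)$ and $X_1=\spec A$. Let $V_1=\proj A[t_1]$ be the projective cone and $H_1=(t_1=0)$. Let $\Delta_1$ and $D_1$ be the cones over $\Delta$ and $D$. On $X_1$ we have $D_1=(f=0)$, where $f\in A_1$ is the canonical section.

The pair $\bigl(V_1,H_1+\Delta_1+(1-\epsilon)D_1\bigr)$ is lc, and its log canonical divisor is $\Q$-linearly trivial. To see this, let $P\to V_1$ be the weighted blow-up of the vertex given by the grading. It has a morphism $P\to S$ with disjoint sections $H_0,H_1$. The log canonical divisor of $P$, with boundary $H_0+H_1$ plus the preimage of $B$, is the pull-back of $K_S+B$. Locally on $S$, after the quasi-\'etale cover that makes $D$ Cartier, $P$ becomes a product with $(\PP^1,0+\infty)$. So the pair on $P$ is lc, and the contraction of $H_0$ is crepant.

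\medskip\noindent{\it The cover.} The class group of $X_1$ is $\operatorname{Cl}(S)/\Z[D]$, and $K_{X_1}+\Delta_1$ corresponds to $K_S+\Delta$. Let $N$ be the least positive integer such that $N(K_{X_1}+\Delta_1)$ is an integral, principal divisor. Then $N(K_S+\Delta)$ is linearly equivalent to an integer multiple of $D$. This multiple is $-N(1-\epsilon)$, so $N\epsilon$ is a positive integer. In particular,
\begin{equation}\label{index.eq}
N\geq 1/\epsilon .
\end{equation}

Since $\Delta_1$ has standard coefficients and $\rdown{\Delta_1}=0$, the pair $(X_1,\Delta_1)$ has an index 1 cover $X=\spec R\to X_1$; see \cite[Sec.2.3]{Kol13}. Here $X$ is normal and irreducible, and the cover has degree $N$. In codimension 1 it ramifies only over $\Delta_1$, and $K_X$ is the pull-back of $K_{X_1}+\Delta_1$. The cover is obtained by taking an $N$th root of a homogeneous rational function, so the grading of $A$ extends to a grading of $R$ by nonnegative rational numbers, with $R_0=\C$. Rescale it as in Definition~\ref{cone.defn}, and let $e$ be the degree of $f$.

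Let $V$ and $H$ be as in that definition, and let $L\sim eH$ be the closure of $(f=0)\subset X$. It is reduced, since the cover is \'etale over the generic point of $D_1$. Setting $t_1=t^e$ gives a finite morphism $V\to V_1$ of degree $N$. It pulls back $K_{V_1}+H_1+\Delta_1$ to $K_V+H$, and $D_1$ to $L$. Hence $\bigl(V,H+(1-\epsilon)L\bigr)$ is lc,
\begin{equation}\label{cover.eq}
-(K_V+H)\sim_\Q(1-\epsilon)L\quad\mbox{and}\quad(L^n)=N\,(D^{n-1}).
\end{equation}

\medskip\noindent{\it The slopes.} Let the $w_i$ be the slopes of $(V,H,L)$. Since $c_1(\cT)=-(K_V+H)$, (\ref{cover.eq}) gives (1). In particular, $w_1>0$.

Consider the indices $k<n$ with $w_k>w_{k+1}$ in increasing order. If $w_k>0$, then Proposition~\ref{partial.prop} gives (2) for $k$. Therefore
\[
w_{k+1}+\cdots+w_n\geq\delta(k)-\epsilon>0,
\]
and so $w_{k+1}>0$. By induction, (2) holds for every such $k$, and $w_n>0$. Finally, Proposition~\ref{volume.prop}, (\ref{index.eq}) and (\ref{cover.eq}) give (3).
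\end{proof}

\subsection*{Proof of Theorems~\ref{sharp.thm} and \ref{sqrt.thm}}{\ }

\begin{cor}\label{key.cor}
Let $n\geq 3$ and $\delta(n)<\eta\leq\frac12\delta(n-1)$. Then there are $0<\epsilon<\eta$ and $w_1\geq\cdots\geq w_n>0$ that satisfy {\rm (\ref{main.ineq}.1--2)} and
\[
v(n-2)\cdot w_1\cdots w_n\leq\epsilon^{n-1}.
\]
\end{cor}

\begin{proof}
Take $S,\Delta,D,\epsilon$ from Lemma~\ref{reduction.lem}. Since $(S,\Delta+D)$ is lc, so is $(D^\nu,\diff\Delta)$, and its coefficients are standard by Lemma~\ref{diff.lem}. Its log canonical divisor is numerically equivalent to the ample divisor $\epsilon D|_{D^\nu}$. Hence $\epsilon^{n-2}(D^{n-1})\geq v(n-2)$. Now use (\ref{main.ineq}.3).
\end{proof}

The next lemma is the majorization argument of \cite{Sou}, adapted to repeated slopes.

\begin{lem}\label{major.lem}
Let $w_1\geq\cdots\geq w_n>0$ have sum at least $1-1/u_n$. Assume that $w_1+\cdots+w_k\leq 1-1/u_k$ whenever $k<n$ and $w_k>w_{k+1}$. Then $w_1\cdots w_n\geq 1/u_n$.
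\end{lem}

\begin{proof}
Call $k$ a break if $k=0$, $k=n$ or $w_k>w_{k+1}$, and let $b$ be the largest break below $n$. Decrease $w_{b+1}=\cdots=w_n$ by a common amount so that the total sum becomes $1-1/u_n$. The new sequence $w'$ is nonincreasing. It is positive, because $w_1+\cdots+w_b\leq 1-1/u_b<1-1/u_n$.

The inequality $\sum_{i\leq k}w'_i\leq\sum_{i\leq k}1/c_i$ holds at every break, with equality for $k=n$. Between consecutive breaks its left side is linear in $k$, while its right side is concave. So it holds for all $k$; that is, $(1/c_i)$ majorizes $w'$. Karamata's inequality for the logarithm gives $\prod w_i\geq\prod w'_i\geq\prod 1/c_i=1/u_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp.thm}]
By Lemma~\ref{local.lem} and Example~\ref{sylv.exmp}, $\delta(n)\leq\lcg(n)\leq 1/u_n$. Thus for (1) and (2) it is enough to show that $\delta(n)\geq 1/u_n$. By induction, $\delta(k)=1/u_k$ for $k<n$.

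Suppose that $\delta(n)<1/u_n$. Corollary~\ref{key.cor} applies with $\eta=1/u_n$. Together with Lemma~\ref{major.lem}, it gives an $\epsilon<1/u_n$ such that
\[
\epsilon^{n-1}\geq v(n-2)/u_n=u_n^{-(n-1)}.
\]
This is a contradiction.

For (3), suppose that a divisor $E$ over $S$ has log discrepancy less than $\delta(n)$. Extract $E$ if it is exceptional. The crepant boundary is $\delta(n)$-standard, and the coefficient of $E$ lies in $\bigl(1-\delta(n),1\bigr)$. This violates ($*$).

For (4), let $E$ be a component of $\rdown{\Delta}$ and set $M=K_Y+\Delta$. Take a log resolution $G\to Y$. Let $\Delta_G$ be the birational transform of $\Delta$ plus the reduced exceptional divisor, and let $E_G$ be the birational transform of $E$. The divisor $K_G+\Delta_G$ is big and has the same section ring as $M$. Since bigness is an open condition, (\ref{psef.lem}.1) shows that $K_G+\Delta_G-\delta(n)E_G$ is pseudo-effective. So, for every $s<\delta(n)$, some effective $\Q$-divisor $\Q$-linearly equivalent to $M$ has multiplicity at least $s$ along $E$.

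Consider the Okounkov body of $M$ for a flag that starts with $E$ and is centered at a general point of $E$; see \cite{LM}. Its volume is $(M^{n-1})/(n-1)!$, and its first coordinate reaches $\delta(n)$. Since $M$ is ample, its slice over $0$ has volume $(M^{n-2}\cdot E)/(n-2)!$. The body is convex, so it contains a cone of height $\delta(n)$ over this slice. Using adjunction to $E^\nu$ and Lemma~\ref{diff.lem}, we get
\[
(M^{n-1})\geq\delta(n)\,(M^{n-2}\cdot E)\geq\delta(n)\,v(n-2)=u_n^{-(n-1)}.
\]
The bounds in (3) and (4) are attained by Example~\ref{sylv.exmp}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sqrt.thm}]
The first inequality is Lemma~\ref{local.lem}. Set $v=\min_{1\leq m\leq n-2}v(m)$ and $\eta=\frac14(2n)^{-n/2}\sqrt v$. Note that $v\leq\frac1{42}$. By induction on $n$, and since $\delta(2)=\frac16$, we have $\delta(k)\geq 2\eta$ for all $k<n$.

Suppose that $\delta(n)<\eta$, and take $\epsilon$ and the $w_i$ from Corollary~\ref{key.cor}. Given $j$, let $k$ be the number of indices $i$ with $w_i>w_j$. By (\ref{main.ineq}.1--2),
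\[
n\,w_j\geq w_{k+1}+\cdots+w_n\geq\delta(k)-\epsilon\geq\tfrac12\delta(k)\geq\tfrac12\delta(j-1).
\]
As $\delta(0)\delta(1)\delta(2)=\frac1{12}$, it follows that $\prod w_j\geq\frac1{12}(2n)^{-n}\eta^{n-3}$. Therefore
\[
\epsilon^{n-1}\geq\tfrac1{12}(2n)^{-n}v\,\eta^{n-3}=\tfrac43\eta^{n-1},
\]
which contradicts $\epsilon<\eta$.
\end{proof}

\subsection*{Questions and comments}{\ }

\noindent
The proof of Theorem~\ref{sharp.thm} uses the volume conjecture only for the divisors $D$ of Lemma~\ref{reduction.lem}, and these are ample divisors on Fano varieties. More precisely, suppose that $n$ is the least integer with $\delta(n)<1/u_n$. Then Theorem~\ref{main.ineq} and Lemma~\ref{major.lem} show that every such $D$, for $\eta=1/u_n$, satisfies $(D^{n-1})\leq\epsilon\,u_n<1$. So the equalities $\delta(n)=1/u_n$ for all $n$, and hence the gap conjecture, would follow from a positive answer to the next question.

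\begin{ques}
Let $S,\Delta,D,\epsilon$ be as in Theorem~\ref{main.ineq}, with $\epsilon\leq 1/u_n$. Is $(D^{n-1})\geq 1$?
\end{ques}

It would be enough to know that $|D|$ defines a generically finite map. In Example~\ref{sylv.exmp}, $D$ is a hyperplane.

\begin{thebibliography}{BCHM10}

\bibitem[AKN15]{AKN} G.~Averkov, J.~Kr\"umpelmann and B.~Nill, \emph{Largest integral simplices with one interior integral point: solution of Hensley's conjecture and related results}, Adv. Math. \textbf{274} (2015).

\bibitem[AM04]{AM} V.~Alexeev and S.~Mori, \emph{Bounding singular surfaces of general type}, in: Algebra, arithmetic and geometry with applications, Springer, 2004.

\bibitem[BCHM10]{BCHM} C.~Birkar, P.~Cascini, C.~D. Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[BM16]{BM} F.~Bogomolov and M.~McQuillan, \emph{Rational curves on foliated varieties}, in: Foliation theory in algebraic geometry, Springer, 2016.

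\bibitem[CP15]{CP15} F.~Campana and M.~P\u{a}un, \emph{Orbifold generic semi-positivity: an application to families of canonically polarized manifolds}, Ann. Inst. Fourier \textbf{65} (2015).

\bibitem[CP19]{CP19} F.~Campana and M.~P\u{a}un, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES \textbf{129} (2019).

\bibitem[Fle84]{Fle} H.~Flenner, \emph{Restrictions of semistable bundles on projective varieties}, Comment. Math. Helv. \textbf{59} (1984).

\bibitem[GMSY07]{GMSY} J.~P. Gauntlett, D.~Martelli, J.~Sparks and S.-T. Yau, \emph{Obstructions to the existence of Sasaki--Einstein metrics}, Comm. Math. Phys. \textbf{273} (2007).

\bibitem[HMX13]{HMX13} C.~D. Hacon, J.~McKernan and C.~Xu, \emph{On the birational automorphisms of varieties of general type}, Ann. of Math. \textbf{177} (2013).

\bibitem[HMX14]{HMX14} C.~D. Hacon, J.~McKernan and C.~Xu, \emph{ACC for log canonical thresholds}, Ann. of Math. \textbf{180} (2014).

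\bibitem[HS26]{HS} Y.~He and V.~V. Shokurov, \emph{On the gap of thresholds}, arXiv:2610.30020.

\bibitem[KK22]{KK} J.~Koll\'ar and S.~J Kov\'acs, \emph{Du~Bois property of log centers}, arXiv:2209.14480.

\bibitem[KM98]{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[Kol94]{Kol94} J.~Koll\'ar, \emph{Log surfaces of general type; some remarks}, Contemp. Math. \textbf{162} (1994).

\bibitem[Kol97]{Kol97} J.~Koll\'ar, \emph{Singularities of pairs}, Proc. Sympos. Pure Math. \textbf{62} (1997).

\bibitem[Kol08]{Kol08} J.~Koll\'ar, \emph{Which powers of holomorphic functions are integrable?}, arXiv:0805.0756.

\bibitem[Kol13]{Kol13} J.~Koll\'ar, \emph{Singularities of the minimal model program}, with the collaboration of S.~Kov\'acs, Cambridge Univ. Press, 2013.

\bibitem[KST07]{KST} S.~Kebekus, L.~Sol\'a Conde and M.~Toma, \emph{Rationally connected foliations after Bogomolov and McQuillan}, J. Algebraic Geom. \textbf{16} (2007).

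\bibitem[LM09]{LM} R.~Lazarsfeld and M.~Musta\c{t}\u{a}, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009).

\bibitem[LS23]{LS} J.~Liu and V.~V. Shokurov, \emph{Optimal bounds on surfaces}, arXiv preprint, 2023.

\bibitem[MR82]{MR} V.~B. Mehta and A.~Ramanathan, \emph{Semistable sheaves on projective varieties and their restriction to curves}, Math. Ann. \textbf{258} (1982).

\bibitem[Sou05]{Sou} K.~Soundararajan, \emph{Approximating 1 from below using $n$ Egyptian fractions}, arXiv preprint, 2005.

\end{thebibliography}

\end{document}
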